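\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ran}{Ran}
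\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}\ }

\title{Pure point spectrum is not generic in dimensions $d\ge4$.\\
Seed insertion and second Chern numbers of real Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Avila and Damanik recently proved that a generic bounded potential on $\Z$ gives a Schr\"odinger operator with pure point spectrum and Cantor essential spectrum. We show that both conclusions fail on $\Z^d$ for every $d\ge4$. For a dense open set of potentials the spectrum contains an interval, and for a generic potential the interior of the spectrum contains no eigenvalue. The proof inserts a topologically nontrivial seed into an arbitrary background by a perturbation of arbitrarily small supremum norm. The same construction yields smooth real periodic potentials on $\R^d$, $d\ge4$, with a spectral gap of any prescribed even second Chern number. Hence Panati's theorem on exponentially localized Wannier functions for $-\Delta+V$ does not extend beyond dimension three.
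\end{abstract}

\begin{quotation}\small
\noindent\textit{Keywords.} Schr\"odinger operators, generic spectral type, Cantor spectrum, thin-layer construction, second Chern number, Wannier functions.

\smallskip
\noindent\textit{2020 Mathematics Subject Classification.} Primary 47A10, 81Q10. Secondary 35J10, 47A53, 81Q70.
\end{quotation}

\section{Introduction and main result}

We study discrete Schr\"odinger operators with bounded real potentials. For $V\in\ell^\infty(\Z^d):=\ell^\infty(\Z^d;\R)$, let $H_V$ act on $\ell^2(\Z^d)$ by
\begin{equation}\label{eq:H}
(H_Vu)(x):=-\sum_{|y-x|=1}u(y)+V(x)u(x).
\end{equation}
A property is \emph{generic} if it holds on a dense $G_\delta$ subset of $\ell^\infty(\Z^d)$ with the supremum norm. For $d=1$, Avila and Damanik \cite{AD26} proved that generically $H_V$ has pure point spectrum and its essential spectrum is a Cantor set. We settle the corresponding question in all dimensions $d\ge4$, where the answer is the opposite one.

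\begin{theorem}\label{thm:main}
Let $d\ge4$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $V\in\ell^\infty(\Z^d)$ and $\eps>0$, there exist $V_1\in\ell^\infty(\Z^d)$, $E\in\R$ and $\eta>0$ such that $\|V_1-V\|_\infty\le\eps$ and
\[
[E-\eta,E+\eta]\subset\sigma(H_{V'})\qquad\text{whenever }\|V'-V_1\|_\infty\le\eta .
\]
In particular, the spectrum contains an interval for a dense open set of potentials.
\item For generic $V\in\ell^\infty(\Z^d)$, the interior of $\sigma(H_V)$ is nonempty and contains no eigenvalue. In particular, the potentials for which $H_V$ has pure point spectrum form a meager set.
\end{enumerate}
\end{theorem}

The intervals in Theorem~\ref{thm:main} have a topological origin. The operators \eqref{eq:H} are real, so their first Chern numbers vanish. From dimension four on, reality leaves room for a nonzero \emph{second} Chern number $\Ch_2$, defined in \eqref{eq:ch2}. Our second result shows that a scalar potential alone can produce it, both on the lattice and in the continuum.

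\begin{theorem}\label{thm:chern}
Let $d\ge4$ and $\kappa\in\Z\setminus\{0\}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every periodic $V\in\ell^\infty(\Z^d)$ and $\eps>0$, there is a periodic $V_1$ with $\|V_1-V\|_\infty\le\eps$ such that $H_{V_1}$ has a spectral gap with second Chern number $2\kappa$.
\item There is a smooth, real, $\Z^d$-periodic function $\mathcal V$ such that $-\Delta+\mathcal V$ on $L^2(\R^d)$ has a spectral gap with second Chern number $2\kappa$.
\end{enumerate}
In both cases, the bands below this gap have no orthonormal basis of exponentially localized Wannier functions.
\end{theorem}

Time-reversal symmetry excludes odd values \cite{DG}, so all admissible nonzero values occur.

\subsection{Background}

The study of Baire-generic spectral types goes back to Simon \cite{Simon}, del Rio, Makarov and Simon \cite{DMS}, and Gordon \cite{Gordon}. They found singular continuous spectrum to be generic in many settings, for instance for potentials with values in a fixed interval under the product topology. For one-dimensional ergodic operators, generic continuous sampling functions give no absolutely continuous spectrum \cite{AD05} and, for suitable dynamics, Cantor spectrum \cite{ABD}. The theorem of \cite{AD26} concerns the norm topology on all bounded potentials on $\Z$. There the essential spectrum is generically a Cantor set of zero weight for every spectral measure.

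In higher dimensions, Cantor spectrum is known for special families, such as separable limit-periodic potentials \cite{DFG} and monotone quasiperiodic potentials \cite{KPS}. Intervals occur for periodic and random potentials, and absolutely continuous spectrum was recently obtained for the weakly disordered Anderson model in $d\ge3$ \cite{OAI}. These results concern nowhere dense or probabilistically typical families, and do not decide what happens on an open subset of $\ell^\infty$. Indeed, periodic and random potentials give intervals also for $d=1$, where by \cite{AD26} an arbitrarily small perturbation destroys them. To our knowledge, no potential on any $\Z^d$ was previously known to have an interval of spectrum that survives all small perturbations of the potential.

Theorem~\ref{thm:chern} concerns an older problem: whether every isolated group of bands of a real periodic operator $-\Delta+V$ has exponentially localized Wannier functions. This was proved by Kohn \cite{Kohn} in one dimension, by Nenciu \cite{Nenciu} for a single band in any dimension, and by Panati \cite{Panati} for any group of bands in $d\le3$; see also \cite{BPCMM,Kuchment}. For $d=4$ the second Chern class is a possible obstruction \cite{DL,DG}. It is realized by abstract bundles \cite{DG} and by tight-binding models with specially designed hopping terms \cite{Price}. We know of no earlier example of the form $-\Delta+V$.

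Our method resembles in outline the thin-layer construction that Ammari, Gao and Qiu \cite{AGQ} introduced for the Bethe--Sommerfeld problem. They fix a gapped seed with a prescribed Chern number and insert it into an arbitrary background at small cost. Layers of logarithmic thickness screen the cells from one another, and the gap and its invariant survive later perturbations. Baire's theorem then gives a generic statement. We borrow the idea of inserting a seed with a prescribed Chern number, with two changes. Their insertion rests on the scale invariance of divergence-form operators and is small only in $L^1$. As they point out, this scaling is not available for bounded potentials, so we need a different way to insert. Also, we use the invariant to keep a gap \emph{closed}.

Several other ingredients have known precedents. Simulating a graph by weak tunnelling goes back to Colin de Verdi\`ere \cite{CdV}. Placing an auxiliary state on each edge is the subdivision gadget of Oliveira and Terhal \cite{OT}. That an interface between phases of different index has no gap is a standard form of the bulk--boundary correspondence \cite{PSB,DZ}; a related obstruction for complex operators on $\Z^2$ appears in \cite{LW}. The main new ingredient is Proposition~\ref{prop:insert}, which simulates any real seed by a small potential in a background without any regularity or periodicity.

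\subsection{Main idea of the proof and outline of paper}

Section~\ref{sec:seed} provides a real finite-range operator $S$ on $\Z^4$ with a gap at zero and $\Ch_2(S)=2$. The proof of Theorem~\ref{thm:main} then rests on three observations.
\begin{itemize}
\item[(i)] At an energy $E$ slightly below the spectrum of the background, the Green function is positive and decays exponentially. Positivity lets us write down a shallow well of any prescribed shape, whose ground state has energy exactly $E$ and is spread evenly over the well.
\item[(ii)] We shape such wells as thin tubes along the graph of the seed, and separate neighboring tubes by screening layers. Tiny changes of the depths then fix the signs and sizes of the effective hopping terms. Thus any real seed can be simulated (Section~\ref{sec:insert}).
\item[(iii)] The interface between $S$ and a trivial phase has zero in its spectrum, and so does every nearby short-range operator (Section~\ref{sec:stability}). Inserting this interface produces a stable interval.
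\end{itemize}
Section~\ref{sec:main-proof} completes the proof of Theorem~\ref{thm:main}. In Section~\ref{sec:chern} we insert $S$ periodically and pass to the continuum by means of thin walls, which proves Theorem~\ref{thm:chern}.

\subsection{Perspectives}\label{sec:perspective}

We do not determine whether the continuous spectrum in Theorem~\ref{thm:main} is singular or absolutely continuous. We also leave the dimensions two and three open. The insertion works for $d\ge3$, but real periodic operators have trivial Bloch bundles for $d\le3$ \cite{Panati}, so no seed of our kind exists there. This suggests that four is the exact threshold.

\begin{conjecture}
For $d\in\{2,3\}$ and generic $V\in\ell^\infty(\Z^d)$, the operator $H_V$ has nowhere dense, pure point spectrum.
\end{conjecture}

\subsection{Notation and preliminaries}

On $\Z^d$ we write $|\cdot|$ for the $\ell^1$ norm. Connectedness refers to nearest neighbors, and $\T^d:=\R^d/2\pi\Z^d$. For a finite cube $Q$, let $\lambda(V;Q)$ be the lowest eigenvalue of the restriction of $H_V$ to $\ell^2(Q)$.

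A \emph{lattice space} is a space $\ell^2(Y)$ together with a position map $n:Y\to\Z^d$ whose fibers have uniformly bounded size. A bounded operator between lattice spaces has \emph{finite range} if its entries vanish when $|n(y)-n(y')|$ is large. It is \emph{band-dominated} if it is a norm limit of finite-range operators. Sums, products and adjoints of band-dominated operators are band-dominated. So is the inverse of an invertible self-adjoint one, being a norm limit of polynomials in it.

Suppose that $\Z^d$ acts freely on $Y$, compatibly with $n$. An operator commuting with this action is called \emph{periodic}. A periodic band-dominated operator $A$ has a continuous matrix symbol $A(k)$, $k\in\T^d$. If $A$ is self-adjoint and invertible, the projections $P(k):=\one_{(-\infty,0)}(A(k))$ define a vector bundle $\cN(A)$ over $\T^d$. Its isomorphism class is constant along norm-continuous paths of such operators. For $d\ge4$, let $\Ch_2(A)$ be the integral of the Chern character of $\cN(A)$ over $\T^4\times\{0\}$. For smooth $P$,
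\begin{equation}\label{eq:ch2}
\Ch_2(A)=-\frac1{8\pi^2}\int_{\T^4\times\{0\}}\tr\bigl(P\,dP\wedge dP\wedge dP\wedge dP\bigr).
\end{equation}
This number is additive under direct sums and vanishes for trivial bundles. If $H$ is a periodic Schr\"odinger operator on $\Z^d$ or $\R^d$ and $E\notin\sigma(H)$, then $\cN(H-E)$ is the usual Bloch bundle of the bands below $E$. We call $\Ch_2(H-E)$ the second Chern number of that gap.

We shall repeatedly use the following form of the Schur complement.

\begin{lemma}\label{lem:schur}
Let $X=\left(\begin{smallmatrix}A&B\\B^*&D\end{smallmatrix}\right)$ be self-adjoint and band-dominated on a direct sum of two lattice spaces, with $D$ invertible. Then $X/D:=A-BD^{-1}B^*$ is band-dominated, and it is invertible if and only if $X$ is. If $X$ is also periodic and invertible, then $\cN(X)\cong\cN(X/D)\oplus\cN(D)$.
\end{lemma}

\begin{proof}
Let $Z_s:=\left(\begin{smallmatrix}1&0\\sD^{-1}B^*&1\end{smallmatrix}\right)$, which is invertible. The path $Z_s^*\bigl((X/D)\oplus D\bigr)Z_s$, $0\le s\le1$, joins $(X/D)\oplus D$ to $X$.
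\end{proof}

\section{A real four-dimensional seed from a Dirac model}\label{sec:seed}

We first fix the class of operators that will be inserted.

\begin{definition}[Seed]
Let $\cA:=\Z^d\times\{1,\dots,N\}$, with the first component as position. A \emph{seed} is a real symmetric matrix $h=(h_{ab})_{a,b\in\cA}$ of finite range whose entries take finitely many values.
\end{definition}

The seed that we need is the real form of the lattice Dirac model of \cite{QHZ}.

\begin{lemma}\label{lem:seed}
There is a periodic seed $S$ on $\ell^2(\Z^4;\C^8)$ with $\sigma(S)\cap(-1,1)=\varnothing$ and $\Ch_2(S)=2$. Its image under the reflection $n_1\mapsto-n_1$ has $\Ch_2=-2$.
\end{lemma}

\begin{proof}
\step{1} Let $\Gamma_1,\dots,\Gamma_5$ be anticommuting Hermitian $4\times4$ matrices with $\Gamma_j^2=1$. Put $s_j:=1-\cos k_j$ and
\[
\xi(k):=\Bigl(\sin k_1,\dots,\sin k_4,\ \sum_{j=1}^4s_j-1\Bigr).
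\]
Let $A$ be the finite-range operator with symbol $\sum_j\xi_j(k)\Gamma_j$. Since $\sin^2k_j=2s_j-s_j^2$,
\[
A(k)^2=|\xi(k)|_2^2=1+\sum_{i\ne j}s_is_j\ge1 .
\]
The map $\xi/|\xi|_2:\T^4\to\mathbb S^4$ takes the value $(0,0,0,0,-1)$ only at $k=0$, where it is a local diffeomorphism. It therefore has degree $\pm1$. The bundle $\cN(A)$ is the pullback under this map of a half-spinor bundle of $\mathbb S^4$, whose Chern character has integral $\pm1$. Hence $\Ch_2(A)=\pm1$.

\step{2} Write $A=A_1+\ii A_2$ with real matrices $A_1,A_2$, and set
\[
S:=\begin{pmatrix}A_1&-A_2\\A_2&A_1\end{pmatrix}.
\]
This is a periodic seed. A constant unitary conjugates it to $A\oplus\overline A$. If $P(k)$ is the negative spectral projection of $A(k)$, then that of $\overline A$ is $\overline{P(-k)}$. The form in \eqref{eq:ch2} is real, and $k\mapsto-k$ preserves the orientation of $\T^4$. Thus $\Ch_2(\overline A)=\Ch_2(A)$ and $\Ch_2(S)=\pm2$. The reflection of one coordinate reverses the orientation, so we may assume that the sign is positive.
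\end{proof}

For $d>4$ we let $S$ act on $\ell^2(\Z^d;\C^8)$ in the first four variables. The conclusions of Lemma~\ref{lem:seed} are unchanged.

\section{Insertion of a seed by thin tubes and screening layers}\label{sec:insert}

The insertion takes place just below the spectrum of the background. All we ask is that the bottom of the spectrum be nearly attained in every cube of a fixed size.

\begin{definition}[Admissible background]
Let $E\in\R$, $\eps>0$ and $\ell\in\mathbb N$. A potential $V\in\ell^\infty(\Z^d)$ is \emph{$(E,\eps,\ell)$-admissible} if
\begin{equation}\label{eq:adm}
H_V\ge E+\eps,\qquad \lambda(V;Q)\le E+2\eps\quad\text{for every cube $Q$ with $\ell^d$ sites.}
\end{equation}
\end{definition}

\begin{proposition}\label{prop:insert}
Let $d\ge3$, let $V$ be $(E,\eps,\ell)$-admissible, let $h$ be a seed, and let $\theta>0$. There exist a potential $U$ with $0\le U\le3\eps$ and a number $\eta>0$ with the following property. For every real $w$ with $\|w\|_\infty\le\eta$, there is a self-adjoint band-dominated operator $h^w$ on $\ell^2(\cA)$ such that
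\begin{equation}\label{eq:insert}
\|h^w-h\|\le\theta,\qquad
E\in\sigma(H_{V-U+w})\iff0\in\sigma(h^w).
\end{equation}
Suppose moreover that $V$ is $\ell\Z^d$-periodic, that $h$ is periodic and invertible, and that $\theta<\|h^{-1}\|^{-1}$. Then $U$ can be chosen periodic, and $\cN(H_{V-U}-E)$ is isomorphic to the direct sum of $\cN(h)$ and a trivial bundle.
\end{proposition}

\subsection{Roadmap of the proof}

Set $K:=H_V-E\ge\eps$ and $G:=K^{-1}$. The construction has one large parameter $L$, the length of the tubes. The positive constants $c,C$ may depend on $d,V,E,\eps,\ell,h$, but not on $L$. We begin with two properties of the Green function.

\begin{lemma}\label{lem:green}
For all $x,x',y\in\Z^d$ with $|x-x'|=1$,
\begin{equation}\label{eq:green}
0<G(x,y)\le Ce^{-c|x-y|},\qquad G(x,x)\ge c,\qquad G(x',y)\le CG(x,y).
\end{equation}
\end{lemma}

Divide $\Z^d$ into the \emph{blocks} $Q_z:=\ell z+\{0,\dots,\ell-1\}^d$, $z\in\Z^d$. Let $\psi_z$ be the positive ground state of $H_V$ restricted to $Q_z$, normalized by $\max\psi_z=1$ and extended by zero. Put $f:=\sum_z\psi_z$.

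A \emph{well} is a finite connected union of blocks. For a well $T$, define the functions
\begin{equation}\label{eq:well}
\phi_T:=G(f\one_T),\qquad U_T:=\frac{f\one_T}{\phi_T},\qquad v_T:=U_T^{1/2}\phi_T .
\end{equation}
Then $(K-U_T)\phi_T=0$, so the potential $-U_T$ creates a bound state at energy $E$. The next lemma says that this potential is small, and that the state is simple with a polynomial gap. We state it for the Birman--Schwinger operator $\cK_T:=U_T^{1/2}GU_T^{1/2}$ on $\ell^2(T)$.

\begin{lemma}\label{lem:well}
We have $c\le f\le1$ on $\Z^d$. For every well $T$, we have $0<U_T\le2\eps$ and $c\le v_T\le C$ on $T$. Moreover,
\[
\cK_Tv_T=v_T,\qquad 1-\cK_T\ge c|T|^{-2}\quad\text{on }v_T^\perp .
\]
\end{lemma}

We use one well for each site $a\in\cA$ and one for each edge in
\[
\cE:=\bigl\{\{a,b\}\subset\cA:\ a\ne b,\ h_{ab}\ne0\bigr\}.
\]
The position $n(e)$ of an edge is the lexicographically smaller of the positions of its endpoints. The wells of $a$ and $e$ should interact only when $a\in e$, and all these interactions should have the same order of magnitude.

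\begin{lemma}\label{lem:network}
Let $d\ge3$. There is an integer $M$ such that the following holds for all large odd $L$, with $p:=\ell LM$. There are pairwise disjoint wells $T_i$, $i\in\cA\cup\cE$, and sets $I_{ae}\subset T_a$, $I'_{ae}\subset T_e$ for $a\in e$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $cL\le|T_i|\le CL$, and $T_i$ lies within distance $CL$ of $p\,n(i)$;
\item the numbers $\tau_{ae}:=\sum_{x\in I_{ae}}\sum_{y\in I'_{ae}}f(x)G(x,y)f(y)$ satisfy $L^{-4}\le\tau_{ae}\le CL^{-4}$;
\item if $x$ and $y$ lie in different wells and $|x-y|<L/2$, then $(x,y)$ or $(y,x)$ belongs to one of the sets $I_{ae}\times I'_{ae}$.
\end{enumerate}
If $V$ is $\ell\Z^d$-periodic and $h$ is periodic, the sets can be chosen so that translating the indices by $n\in\Z^d$ translates the sets by $pn$.
\end{lemma}

By (ii) and \eqref{eq:green}, the screening layer between $I_{ae}$ and $I'_{ae}$ has thickness of order $\log L$. It makes the coupling small compared with the internal gap $cL^{-2}$ of a well, and large compared with the unwanted couplings, which are $O(e^{-cL})$.

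Lemmas~\ref{lem:green}--\ref{lem:network} are proved in Appendix~\ref{app:aux}. We now deduce the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:insert}]
Take the wells of Lemma~\ref{lem:network}, let $T$ be their union, and write $U_i,v_i$ for $U_{T_i},v_{T_i}$. Put
\[
t:=L^{-5},\qquad \eta:=L^{-6}.
\]
We give $x\in\Z^d$ the position $\lfloor x/p\rfloor$.

\step{1} \emph{Choice of the depths.} By Lemmas~\ref{lem:well} and~\ref{lem:network}, $cL\le\|v_i\|^2\le CL$. Hence, for $a\in e$,
\[
B_{ae}:=\frac{\tau_{ae}}{t\,\|v_a\|\,\|v_e\|}\in[c,C].
\]
Set $B_{ae}:=0$ if $a\notin e$. For $e=\{a,b\}\in\cE$ and then for $a\in\cA$, define
\[
\delta_e:=-\frac{B_{ae}B_{be}}{h_{ab}},\qquad
\delta_a:=h_{aa}+\sum_{e\ni a}\frac{B_{ae}^2}{\delta_e}.
\]
The entries of $h$ take finitely many values, and each site lies on boundedly many edges. So $c\le|\delta_e|\le C$, $|\delta_a|\le C$ and $\|B\|\le C$. With the diagonal matrices $D_\cA:=(\delta_a)$ and $D_\cE:=(\delta_e)$, these choices give the exact identity
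\begin{equation}\label{eq:gadget}
D_\cA-BD_\cE^{-1}B^*=h .
\end{equation}
We define
\[
U:=\sum_{i\in\cA\cup\cE}\frac{U_i}{1+t\delta_i}.
\]
The wells are disjoint, so $0\le U\le3\eps$ for large $L$.

\step{2} \emph{Reduction to the wells.} Let $W:\ell^2(T)\to\ell^2(\Z^d)$ be multiplication by $\sum_iU_i^{1/2}$. Let $\delta$ be the function equal to $\delta_i$ on $T_i$. For $\|w\|_\infty\le\eta$, consider
\[
X:=\begin{pmatrix}K+w&W\\W^*&1+t\delta\end{pmatrix}\quad\text{on }\ell^2(\Z^d)\oplus\ell^2(T).
\]
For large $L$ both diagonal blocks are positive and invertible. The two Schur complements of $X$ are
\[
K+w-U=H_{V-U+w}-E\qquad\text{and}\qquad \cM:=1+t\delta-W^*(K+w)^{-1}W .
\]
By Lemma~\ref{lem:schur}, one is invertible if and only if the other is.

Decompose $W^*GW=\bigoplus_i\cK_{T_i}+\cK_{\rm near}+\cK_{\rm far}$. Here $\cK_{\rm near}$ consists of the entries indexed by the sets $I_{ae}\times I'_{ae}$ and their transposes. The operator $\cK_{\rm far}$ consists of the remaining entries between different wells. Since $f\ge c$, Lemma~\ref{lem:network}(ii) and the Schur test give $\|\cK_{\rm near}\|\le CL^{-4}$. Lemma~\ref{lem:network}(iii) and \eqref{eq:green} give $\|\cK_{\rm far}\|\le Ce^{-cL}$. Also $\|(K+w)^{-1}-G\|\le C\eta$. Thus, in operator norm,
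\begin{equation}\label{eq:M}
\cM=t\delta+\bigoplus_i(1-\cK_{T_i})-\cK_{\rm near}+O(L^{-6}).
\end{equation}

\step{3} \emph{Elimination of the excited states.} The vectors $\hat v_i:=v_i/\|v_i\|$ are orthonormal. They span a subspace $\cH_\parallel\cong\ell^2(\cA)\oplus\ell^2(\cE)$ of $\ell^2(T)$. Let $\cH_\perp$ be its orthogonal complement. Choosing an orthonormal basis of $v_i^\perp$ in each $\ell^2(T_i)$, with position $n(i)$, makes $\cH_\perp$ a lattice space. By Lemma~\ref{lem:network}(i), this change of basis has finite range.

The first two terms of \eqref{eq:M} preserve the splitting $\cH_\parallel\oplus\cH_\perp$, and the second vanishes on $\cH_\parallel$. Since $U_i^{1/2}v_i=f$ on $T_i$, we have $\langle\hat v_a,\cK_{\rm near}\hat v_e\rangle=tB_{ae}$. The matrix elements of $\cK_{\rm near}$ between two vectors $\hat v_i$ indexed both by sites, or both by edges, vanish. Together with Lemma~\ref{lem:well}, this gives
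\[
\cM_{\parallel\parallel}=t\begin{pmatrix}D_\cA&-B\\-B^*&D_\cE\end{pmatrix}+O(L^{-6}),\qquad
\|\cM_{\parallel\perp}\|\le CL^{-4},\qquad
\cM_{\perp\perp}\ge cL^{-2}.
\]
The correction term in the Schur complement therefore has norm at most $CL^{-8}L^2=CL^{-6}$. Hence
\[
Y:=t^{-1}\,\cM/\cM_{\perp\perp}=\begin{pmatrix}D_\cA&-B\\-B^*&D_\cE\end{pmatrix}+O(L^{-1}).
\]

\step{4} \emph{Elimination of the edges.} The block $Y_{\cE\cE}=D_\cE+O(L^{-1})$ has a uniformly bounded inverse. Put $h^w:=Y/Y_{\cE\cE}$. By \eqref{eq:gadget}, $h^w=h+O(L^{-1})$, uniformly in $w$. By Lemma~\ref{lem:schur}, $h^w$ is band-dominated, and it is invertible exactly when $H_{V-U+w}-E$ is. Taking $L$ large proves \eqref{eq:insert}.

In the periodic case, take $w=0$ and make all choices covariantly. Then $U$ is $p\Z^d$-periodic, all the operators above are periodic, and $h^0$ is invertible. The blocks eliminated in Steps 2 and 3 are positive. Lemma~\ref{lem:schur} thus gives
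\[
\cN(H_{V-U}-E)\cong\cN(X)\cong\cN(\cM)\cong\cN(Y)\cong\cN(h^0)\oplus\cN(Y_{\cE\cE}).
\]
The straight segments from $h^0$ to $h$ and from $Y_{\cE\cE}$ to $D_\cE$ consist of invertible operators. So the last bundle is isomorphic to $\cN(h)\oplus\cN(D_\cE)$. The symbol of $D_\cE$ is constant, so $\cN(D_\cE)$ is trivial.
\end{proof}

\section{Stability of the spectrum at an interface}\label{sec:stability}

Let $d\ge4$, and let $\chi$ be the indicator function of $\{n\in\Z^d:\ n_1\ge0,\ n_5=\dots=n_d=0\}$. With $S$ from Lemma~\ref{lem:seed}, define the seed
\[
S^\sharp:=\chi S\chi+(1-\chi).
\]
On the layer $\Z^4\times\{0\}$ it interpolates between $S$ and the identity. Off this layer it is the identity. We need the following version of the bulk--boundary correspondence, in which the perturbation need not be periodic or ergodic.

\begin{proposition}\label{prop:stable}
If $A$ is self-adjoint and band-dominated on $\ell^2(\Z^d;\C^8)$ and $\|A-S^\sharp\|<1/2$, then $0\in\sigma(A)$.
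\end{proposition}

\begin{proof}
Suppose that $A$ is invertible.

\step{1} \emph{Reduction to finite range on $\Z^4$.} Let $\theta:=\|A-S^\sharp\|$. If $d>4$, the block of $A$ off the layer is at least $1-\theta$, and the off-diagonal blocks have norm at most $\theta$. By Lemma~\ref{lem:schur}, the Schur complement on the layer is invertible and band-dominated. Its distance from the restriction of $S^\sharp$ is at most $\theta+\theta^2/(1-\theta)<1$. So we may assume that $d=4$ and $\|A-S^\sharp\|<1$. Invertibility is an open condition, so we may also assume that $A$ has finite range.

\step{2} \emph{A continuous index.} Fix $R,\Theta>1$. Let $\mathcal Y$ be the set of self-adjoint operators on $\ell^2(\Z^4;\C^8)$ of range at most $R$ with spectrum in $[-\Theta,-1/\Theta]\cup[1/\Theta,\Theta]$. On $\mathcal Y$, entrywise convergence is equivalent to strong convergence, and $\mathcal Y$ is compact in this topology. With the Pauli matrices $\sigma_j$ and $y:=x-(\frac12,\frac12,\frac12,\frac12)$, put
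\[
F(x):=\frac{y_4+\ii(y_1\sigma_1+y_2\sigma_2+y_3\sigma_3)}{|y|_2}\in SU(2).
\]
Regard $F$ as a unitary operator on $\ell^2(\Z^4;\C^8\otimes\C^2)$. For $B\in\mathcal Y$, let
\[
P_B:=\one_{(-\infty,0)}(B)\otimes1,\qquad D_B:=FP_BF^*-P_B .
\]

We claim that $D_B$ is compact and depends continuously on $B$ in operator norm. If $q$ is a polynomial, the operator $Fq(B)F^*-q(B)$ has bounded range and entries
\[
q(B)(x,x')\otimes\bigl(F(x)F(x')^*-1\bigr).
\]
These entries are continuous in $B$, and they are $O((1+|x|)^{-1})$ uniformly on $\mathcal Y$. So this operator is compact and norm-continuous in $B$. The claim follows because $P_B$ is a limit of polynomials in $B$, uniformly on $\mathcal Y$.

Following \cite{ASS}, define
\[
\ind B:=\dim\ker(D_B-1)-\dim\ker(D_B+1).
\]
The operator $Z:=1-P_B-FP_BF^*$ anticommutes with $D_B$, and $Z^2+D_B^2=1$. Hence the eigenvalues $\pm\lambda$ of $D_B$ have equal multiplicities for $0<\lambda<1$. It follows that $\ind B=\tr\varphi(D_B)$, where $\varphi$ is any odd continuous function that vanishes near zero and has $\varphi(1)=1$. Thus $\ind$ is continuous on $\mathcal Y$.

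We use two published facts. First, up to a universal sign, $\ind B$ is the Fredholm index of $P_BFP_B$ on $\Ran P_B$ \cite{ASS}. Second, if $B$ is translation invariant, this Fredholm index equals $\pm\Ch_2(B)$; this is the periodic case of the index theorem in \cite{PLB}, see also \cite[Chapter~6]{PSB}. A translate of $F$ differs from $F$ by a compact operator. By the first fact, $\ind$ is therefore invariant under translations of $B$. By the second, $\ind S=\pm2$.

\step{3} \emph{The two sides of the interface.} Choose $R,\Theta$ so that $A\in\mathcal Y$. Let $A_j$ be the translate of $A$ that moves the point $(j,0,0,0)$ to the origin. By compactness, $A_j\to A_\pm\in\mathcal Y$ along subsequences $j\to\pm\infty$. Step 2 gives
\[
\ind A_+=\ind A=\ind A_- .
\]
The corresponding translates of $S^\sharp$ converge to $S$ and to $1$. Hence $\|A_+-S\|<1$ and $\|A_--1\|<1$. The second inequality gives $A_->0$, so $\ind A_-=0$. By the first inequality and Lemma~\ref{lem:seed}, the segment from $A_+$ to $S$ lies in $\mathcal Y$ once $R$ and $\Theta$ are enlarged. So $\ind A_+=\pm2$, a contradiction.
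\end{proof}

\section{Construction of stable intervals: proof of Theorem~\ref{thm:main}}\label{sec:main-proof}

An arbitrary potential need not be admissible, but it resembles an admissible one on a sequence of large cubes. Inserting the interface on these cubes gives part (i). Part (ii) then follows from the next lemma, which holds in every dimension and is proved in Appendix~\ref{app:eig}.

\begin{lemma}\label{lem:noeig}
For generic $V\in\ell^\infty(\Z^d)$, the operator $H_V$ has no eigenvalue in the interior of $\sigma(H_V)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $V$ and $\eps>0$. It suffices to prove (i) with $3\eps$ in place of $\eps$.

\step{1} \emph{An admissible limit.} Let $\lambda_\ell$ be the supremum of $\lambda(V;Q)$ over all cubes with $\ell^d$ sites. This sequence is nonincreasing and bounded. Let $E_*$ be its limit, and choose $\ell$ with $\lambda_\ell\le E_*+\eps$.

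For each $j$ there are arbitrarily large cubes $Q$ with $\lambda(V;Q)\ge E_*-1/j$, and their subcubes satisfy the same inequality. We can therefore choose inductively pairwise disjoint cubes
\[
\Omega_j=x_j+\{-j,\dots,j\}^d\qquad\text{with}\qquad\lambda(V;\Omega_j)\ge E_*-1/j .
\]
Along a subsequence, $V(\cdot+x_j)$ converges pointwise to a bounded potential $V_*$. Testing on finitely supported functions gives $H_{V_*}\ge E_*$. Also $\lambda(V_*;Q)\le\lambda_\ell$ for every cube with $\ell^d$ sites. So $V_*$ is $(E,\eps,\ell)$-admissible with $E:=E_*-\eps$.

\step{2} \emph{Insertion.} Apply Proposition~\ref{prop:insert} to $V_*$, with $h=S^\sharp$ and $\theta=1/4$. Together with Proposition~\ref{prop:stable}, it provides $0\le U\le3\eps$ and $\eta_0>0$ such that
\begin{equation}\label{eq:robust}
E\in\sigma(H_{V_*-U+w})\qquad\text{whenever }\|w\|_\infty\le\eta_0 .
\end{equation}
Set
\[
V_1:=V-\sum_j\one_{\Omega_j}\,U(\cdot-x_j),\qquad\eta:=\eta_0/2 .
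\]
Then $\|V_1-V\|_\infty\le3\eps$, and $V_1(\cdot+x_j)\to V_*-U$ pointwise along the subsequence.

Let $\|V'-V_1\|_\infty\le\eta$ and $|E'-E|\le\eta$. Along a further subsequence, the functions $(V'-V_1)(\cdot+x_j)+E-E'$ converge pointwise to some $w$ with $\|w\|_\infty\le\eta_0$. The translates of $H_{V'}-E'$ then converge strongly to $H_{V_*-U+w}-E$. If $E'\notin\sigma(H_{V'})$, a bound $\|(H_{V'}-E')u\|\ge c\|u\|$ would pass to this limit, contradicting \eqref{eq:robust}. This proves (i).

\step{3} \emph{Genericity.} Intersect the dense open set from (i) with the dense $G_\delta$ set from Lemma~\ref{lem:noeig}. For $V$ in the intersection, $\sigma(H_V)$ contains an open interval without eigenvalues. The spectral projection of that interval is nonzero, so $H_V$ has a nontrivial continuous part. This proves (ii).
\end{proof}

\section{Realization of prescribed second Chern numbers: proof of Theorem~\ref{thm:chern}}\label{sec:chern}

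On the lattice we apply the periodic part of Proposition~\ref{prop:insert}. To pass to the continuum, we surround each unit cube by a thin wall.

\begin{proposition}\label{prop:walls}
Let $V$ be a $p\Z^d$-periodic potential on $\Z^d$, and let $E\notin\sigma(H_V)$. There are a smooth real $p\Z^d$-periodic function $\mathcal V$ on $\R^d$ and a number $E'\notin\sigma(-\Delta+\mathcal V)$ such that $\cN(-\Delta+\mathcal V-E')\cong\cN(H_V-E)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:chern}]
Let $V$ be periodic, and put $E:=\inf\sigma(H_V)-\eps/3$. Some finitely supported function has Rayleigh quotient below $E+2\eps/3$. Every large cube contains a translate of its support by a period. So $V$ is $(E,\eps/3,\ell)$-admissible when $\ell$ is a large multiple of the period.

Let $h$ be the direct sum of $|\kappa|$ copies of $S$ if $\kappa>0$, and of its mirror image if $\kappa<0$. Then $\Ch_2(h)=2\kappa$. Proposition~\ref{prop:insert} with $\theta=1/2$ gives (i), with $V_1=V-U$. Proposition~\ref{prop:walls} then gives (ii), after replacing $\mathcal V(x)$ by $p^2\mathcal V(px)$.

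Finally, suppose that the translates of finitely many exponentially decaying functions by the period lattice form an orthonormal basis of the spectral subspace below the gap. Their Floquet transforms then form a continuous orthonormal frame of the Bloch bundle. The bundle would be trivial, which contradicts $\Ch_2=2\kappa\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:walls}]
\step{1} \emph{One-dimensional walls.} Consider the Kronig--Penney form $\int_\R|u'|^2+\Lambda\sum_{n\in\Z}|u(n)|^2$ for large $\Lambda$. Its Bloch eigenvalues $\omega^2$ at quasimomentum $k$ are determined by
\[
\cos k=\cos\omega+\frac{\Lambda\sin\omega}{2\omega}.
\]
Every solution in $[0,2\pi]$ lies within $O(1/\Lambda)$ of $\pi$ or $2\pi$. Exactly one lies near $\pi$, where the right side is strictly monotone. It is $\omega=\pi-2\pi(1+\cos k)/\Lambda+O(\Lambda^{-2})$. With $t:=2\pi^2/\Lambda$, the lowest band function is therefore
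\[
\pi^2-2t-2t\cos k+O(t^2),
\]
and all other bands lie above $4\pi^2-O(t)$.

A normalized eigenfunction for the lowest band satisfies $|u(0)|^2\le C/\Lambda$, and equals $u(0)\cos\omega x+b\sin\omega x$ on $(0,1)$. So it is within $O(\Lambda^{-1/2})$ of a unimodular multiple of $\sqrt2\sin\pi x$. In particular, the eigenvalue is simple. We choose the eigenfunction $u_k$ to have a positive inner product with $\sin\pi x$. It is then continuous and periodic in $k$.

\step{2} \emph{The lowest band in $\R^d$.} Let $\mathcal L$ be the sum of these operators in the $d$ variables. The Bloch functions $\prod_ju_{k_j}(x_j)$ define an isometry $J:\ell^2(\Z^d)\to L^2(\R^d)$ that commutes with integer translations. Its range is the subspace of the lowest band of $\mathcal L$. With $e_0:=d(\pi^2-2t)$, Step 1 gives
\[
\mathcal LJ=J\bigl(e_0+tH_0+O(t^2)\bigr),\qquad \mathcal L-e_0\ge1\quad\text{on }(\Ran J)^\perp .
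\]
As $\Lambda\to\infty$, $J$ converges in norm to the isometry $J_\infty$ that sends the basis vector at $n$ to the Dirichlet ground state of $n+(0,1)^d$. The step function $\widetilde V(x):=V(\lfloor x\rfloor)$ satisfies $J_\infty^*\widetilde VJ_\infty=V$.

Put $E':=e_0+tE$, $g:=\dist(E,\sigma(H_V))$ and $P:=\one_{(-\infty,E)}(H_V)$. Let $q$ be the quadratic form of $\mathcal L+t\widetilde V-E'$. Its compression by $J$ is $t(H_V-E+o(1))$. Work in the Floquet fiber of quasimomentum $k$ for the lattice $p\Z^d$; all estimates are uniform in $k$. For large $\Lambda$,
\begin{equation}\label{eq:neg}
q[Ja]\le-\tfrac12tg\|a\|^2\qquad\text{for }a\in\Ran P(k).
\end{equation}
For $a\in\ker P(k)$ and $u'\perp\Ran J$ in the form domain,
\begin{equation}\label{eq:pos}
q[Ja+u']\ge t(g-o(1))\|a\|^2-Ct\|a\|\|u'\|+\tfrac12\|u'\|^2\ge\tfrac12tg\|Ja+u'\|^2 .
\end{equation}

\step{3} \emph{Smoothing.} Fix such a $\Lambda$. Let $\mathcal V$ be the mollification, at scale $\rho$, of the sum of $t\widetilde V$ and the wall measure $\Lambda\sum_j\sum_n\delta(x_j-n)$. Let $q'$ be the form of $-\Delta+\mathcal V-E'$. On a period cell, $\|\nabla|u|^2\|_{L^1}\le C\|u\|_{H^1}^2$. The integral of $|u|^2$ over the slice $\{x_j=s\}$ is $\frac12$-H\"older in $s$, with constant $C\|u\|^2_{H^1}$. Hence
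\[
|q'[u]-q[u]|\le C\rho^{1/2}\|u\|_{H^1}^2\le C\rho^{1/2}\bigl(q[u]+C\|u\|^2\bigr).
\]
For small $\rho$, \eqref{eq:neg} and \eqref{eq:pos} therefore hold for $q'$, with $\frac14$ in place of $\frac12$ in the final bounds.

By the min--max principle, $E'$ lies in a gap of $-\Delta+\mathcal V$, and each fiber has exactly $\operatorname{rank}P(k)$ eigenvalues below $E'$. The spectral projection onto these eigenvalues is injective on $J\Ran P(k)$, since $q'\ge0$ on its kernel. It depends continuously on $k$, and so it gives the required isomorphism of bundles.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} shows that the generic spectral picture for bounded potentials depends on the dimension. On $\Z$, small perturbations can always break up the spectrum \cite{AD26}. On $\Z^d$ with $d\ge4$, they can always create an interval that no sufficiently small further perturbation removes. The intervals that we construct are very short, and we have made no attempt to optimize their length.

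Propositions~\ref{prop:insert} and~\ref{prop:walls} contain more than Theorem~\ref{thm:chern}. For $d\ge3$, the Bloch bundle of every real, gapped, finite-range periodic model occurs for some operator $-\Delta+\mathcal V$, up to a trivial summand. The cases $d=2,3$ of the genericity problem, stated in Section~\ref{sec:perspective}, remain open.

\appendix
\section{Proofs of the auxiliary lemmas for Proposition~\ref{prop:insert}}\label{app:aux}

Throughout, $\beta:=\|K\|+1$.

\begin{proof}[Proof of Lemma~\ref{lem:green}]
The matrix $A:=\beta-K$ has range one and nonnegative entries, equal to $1$ between neighbors. As an operator it satisfies $0\le A\le\beta-\eps$. Hence $G=\sum_{j\ge0}\beta^{-j-1}A^j$. This gives
\[
0<G(x,y)\le\eps^{-1}(1-\eps/\beta)^{|x-y|}.
\]
The identity $\beta G=1+AG$ gives $\beta G(x,x)\ge1$ and $\beta G(x,y)\ge G(x',y)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:well}]
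\step{1} \emph{Pointwise bounds.} Write $\lambda_z:=\lambda(V;Q_z)\in[E+\eps,E+2\eps]$. For neighbors $x,y\in Q_z$, the eigenvalue equation gives
\[
\psi_z(y)\le(V(x)-\lambda_z)\psi_z(x)\le\beta\psi_z(x).
\]
So $\beta^{-d\ell}\le f\le1$.

On $Q_z$ we have $K\psi_z=(\lambda_z-E)\psi_z\le2\eps\psi_z$. Off $Q_z$ we have $K\psi_z\le0$. Summing over the blocks of $T$ gives $K(f\one_T)\le2\eps f\one_T$ pointwise. Since $G$ preserves positivity, it follows that $f\one_T\le2\eps\phi_T$, that is, $U_T\le2\eps$. Also $\phi_T\le C$ by \eqref{eq:green}. Hence $v_T^2=f\phi_T\in[c,C]$ on $T$.

\step{2} \emph{The gap.} We have $U_T^{1/2}v_T=f\one_T$, so $\cK_Tv_T=U_T^{1/2}\phi_T=v_T$. For $u=v_Tg\in\ell^2(T)$, this relation yields the ground state representation
\[
\langle u,(1-\cK_T)u\rangle=\frac12\sum_{x,y\in T}f(x)G(x,y)f(y)\,|g(x)-g(y)|^2 .
\]
By \eqref{eq:green}, $G(x,y)\ge c$ for neighbors. So the right side is at least $c\,\mathcal D$, where $\mathcal D$ is the sum of $|g(x)-g(y)|^2$ over neighboring pairs in $T$.

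Fix $x_0\in T$. Each $x\in T$ is joined to $x_0$ by a simple path in $T$, so $|g(x)-g(x_0)|^2\le|T|\mathcal D$. If $u\perp v_T$, then
\[
\|u\|^2\le\|u-g(x_0)v_T\|^2\le C|T|^2\mathcal D .
\]
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:network}]
\step{1} \emph{A coarse embedding.} Let $R$ be the range of $h$. Let $\cE'\supset\cE$ consist of all two-element subsets $\{a,b\}\subset\cA$ with $|n(a)-n(b)|\le R$. The group $\Z^d$ acts freely on $\cA\cup\cE'$, with finitely many orbits. We construct an integer $M$ and pairwise disjoint finite connected sets $C_i\subset\Z^d$, $i\in\cA\cup\cE'$, such that
\[
|C_i|\ge2,\qquad C_{i+n}=C_i+Mn,\qquad C_a\text{ is adjacent to }C_e\text{ if }a\in e .
\]

Choose disjoint closed cubes $\Pi_1,\dots,\Pi_N\subset(0,1)^d$, and put $\Pi_{(n,\alpha)}:=n+\Pi_\alpha$. For one edge $e=\{a,b\}$ in each orbit, choose a smooth arc $\gamma_e$ from $\partial\Pi_a$ to $\partial\Pi_b$ that otherwise avoids all cubes. Since $d\ge3$, a small perturbation makes the projections of these finitely many arcs to $\R^d/\Z^d$ embedded and pairwise disjoint. Define the remaining arcs by translation. By periodicity, the distances between distinct arcs, between distinct cubes, and between an arc and a cube not incident to it have a common positive lower bound.

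For large $M$, let $C_a:=\Z^d\cap M\Pi_a$. For each representative $e=\{a,b\}$, take a lattice path from $C_a$ to $C_b$ that stays within a distance depending only on $d$ of $M\gamma_e$. Stop it at its first visit to $C_b$. Let $C_e$ be the set of its points strictly between its last visit to $C_a$ and this endpoint. These sets and their translates have the required properties when $M$ is large.

From now on we keep only the indices in $\cA\cup\cE$. For each pair $a\in e$ we fix one \emph{contact}, that is, a pair of neighbors $z\in C_a$, $z+\nu\in C_e$. In the periodic case we choose the contacts covariantly.

\step{2} \emph{Tubes.} Write $L=2m+1$. For $z\in\Z^d$, a unit lattice vector $\nu$ and $0\le j\le m$, define the \emph{arm}
\[
I(z,\nu,j):=\bigcup_{r=0}^{j}Q_{Lz+r\nu}.
\]
Arms based at different points $z\ne z'$ are disjoint. Their distance exceeds $L/2$ unless they are \emph{opposite}, meaning that $z'=z+\nu$ and $\nu'=-\nu$. Indeed, in all other cases the indices of their blocks differ by at least $m+1$ in some coordinate. The opposite arms $I(z,\nu,m)$ and $I(z+\nu,-\nu,m)$ are adjacent.

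Let $T_i$ contain the arms $I(z,\nu,m)$ for all $z,\nu$ with $z,z+\nu\in C_i$. In addition, for the contact $(z,z+\nu)$ of $a\in e$, add
\[
I_{ae}:=I(z,\nu,m)\ \text{ to }T_a,\qquad I'_{ae}:=I(z+\nu,-\nu,j_{ae})\ \text{ to }T_e,
\]
where $j_{ae}$ is chosen in Step 3. Whatever this choice, the sets $T_i$ are disjoint wells satisfying (i). Two opposite arms in different wells must come from a contact, which gives (iii).

\step{3} \emph{Thickness of the screening layers.} For a fixed contact, put
\[
\tau(j):=\sum_{x\in I(z,\nu,m)}\ \sum_{y\in I(z+\nu,-\nu,j)}f(x)G(x,y)f(y).
\]
By \eqref{eq:green}, $\tau(0)\le Ce^{-cL}$ and $\tau(m)\ge c$. Passing from $j$ to $j+1$ adds one block, which is a translate of the previous block by $\ell$ lattice steps. The last inequality in \eqref{eq:green}, the symmetry of $G$ and the bounds on $f$ therefore give $\tau(j+1)\le C\tau(j)$.

Let $j_{ae}$ be the least $j$ with $\tau(j)\ge L^{-4}$. For large $L$ it exists and is positive, and (ii) follows. If $V$ is $\ell\Z^d$-periodic, then $f$ and $G$ are invariant under $p\Z^d$, so this choice is covariant.
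\end{proof}

\section{Absence of eigenvalues in the interior of the spectrum}\label{app:eig}

We use the following theorem of del Rio, Makarov and Simon \cite{DMS}, found independently by Gordon \cite{Gordon}. \emph{Let $A$ be self-adjoint with cyclic vector $\varphi$, and let $I\subset\sigma(A)$ be a nondegenerate compact interval. Then $A+s\langle\cdot,\varphi\rangle\varphi$ has no eigenvalue in $I$ for a dense set of $s\in\R$.}

To apply it, we need the spectral measure of a single site to have full support. Step 1 below is an elementary Baire analogue of an almost sure result of Jak\v si\'c and Last \cite{JL}.

\begin{proof}[Proof of Lemma~\ref{lem:noeig}]
Let $\mu_x^V$ be the spectral measure of $H_V$ and $\one_{\{x\}}$. It depends weakly continuously on $V$. For a nondegenerate compact interval $I$ with rational endpoints, the set $\mathcal C_I:=\{V:I\subset\sigma(H_V)\}$ is closed. Let $\mathcal U_I$ be its interior.

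\step{1} \emph{Full support.} Fix $x\in\Z^d$ and a nonempty open interval $J\subset I$. The set $\{V\in\mathcal U_I:\mu_x^V(J)>0\}$ is open. We show that it is dense in $\mathcal U_I$.

Suppose instead that $\mu_x(J)=0$ throughout a neighborhood of some $V\in\mathcal U_I$. Since $J\subset\sigma(H_V)$, there is $y$ with $\mu_y^V(J)>0$. Write $R_{xy}(\zeta)$ and $R^s_{xy}(\zeta)$ for the entries of the resolvents of $H_V$ and $H_V+s\one_{\{y\}}$. For real $s$ and $\zeta\notin\R$,
\begin{equation}\label{eq:rankone}
R^s_{xx}=R_{xx}-\frac{sR_{xy}^2}{1+sR_{yy}} .
\end{equation}
For small $s$, the functions $R_{xx}$, $R_{xy}$ and $R^s_{xx}$ are holomorphic on the connected set $(\C\setminus\R)\cup J$ and real on $J$. Moreover $R_{xy}\not\equiv0$, because $(H_V)^{|x-y|}$ has a nonzero $(x,y)$ entry. By \eqref{eq:rankone} with one small $s\ne0$, the function $R_{yy}$ extends meromorphically across $J$ and is real there.

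Since $\mu_y^V(J)>0$, Stieltjes inversion shows that $R_{yy}$ has a pole in $J$. Choose $E\in J$ close to this pole and different from it, with $R_{xy}(E)\ne0$. Then $s:=-1/R_{yy}(E)$ is small, and by \eqref{eq:rankone} the function $R^s_{xx}$ has a pole at $E$. This is a contradiction.

Let $J$ range over intervals with rational endpoints. Baire's theorem shows that $I\subset\supp\mu_x^V$ for a dense set of $V\in\mathcal U_I$.

\step{2} \emph{Removing the atoms.} For $j\ge1$, the set
\[
\mathcal Z_{I,x,j}:=\bigl\{V:\ \mu_x^V(\{E\})\ge1/j\text{ for some }E\in I\bigr\}
\]
is closed, by weak continuity and the compactness of $I$. Take $V\in\mathcal U_I$ with $I\subset\supp\mu_x^V$, and apply the theorem quoted above on the cyclic subspace of $\one_{\{x\}}$. It gives arbitrarily small $s$ with $V+s\one_{\{x\}}\notin\mathcal Z_{I,x,j}$. By Step 1, $\mathcal U_I\cap\mathcal Z_{I,x,j}$ is therefore nowhere dense.

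The sets $\mathcal C_I\setminus\mathcal U_I$ are nowhere dense as well. Let $V$ lie outside all of these countably many sets, and suppose that $E$ is an eigenvalue in the interior of $\sigma(H_V)$. Choose $I$ with $E\in I\subset\sigma(H_V)$. Then $V\in\mathcal U_I$. Some $\mu_x^V$ has an atom at $E$, so $V\in\mathcal Z_{I,x,j}$ for some $x$ and $j$. This contradiction proves the lemma.
\end{proof}

\end{document}
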